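\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,fullpage}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dR}{\mathbb R}
\newcommand{\dH}{\mathbb H}
\newcommand{\dT}{\mathbb T}
\newcommand{\rP}{\mathscr P}
\newcommand{\rX}{\mathscr X}
\newcommand{\cB}{\mathscr B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\zz}{\mathfrak z}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\tv}{\textsc{tv}}
\newcommand{\tmix}{\mathrm t_{\textsc{mix}}}
\newcommand{\dtv}{\mathrm d_{\textsc{tv}}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
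\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Universality of cutoff for exclusion out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the symmetric exclusion process on an arbitrary network whose reservoirs may have different densities. The process is then non-reversible, with a correlated and generally unknown steady state. We show that the two-sided estimate obtained by Salez for equal densities still holds, including its Hilbert-norm upper bound. If the densities stay at distance $\rho_\star$ from $0$ and $1$, the mixing time is given by a single-particle quantity, up to $O(\log(1/\rho_\star))$ relaxation times. In particular, for fixed $\rho_\star$, cutoff is equivalent to the product condition. We prove that the logarithm is optimal, and that the equivalence fails if an empty reservoir is allowed. On the segment with densities $0$ and $1$, we nevertheless establish the cutoff conjectured by Tran. The main proof combines stable polynomials with stochastic localization.
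\end{abstract}

\tableofcontents

\section{Introduction}

When an exclusion process is connected to reservoirs of unequal densities, a current flows through it forever and long-range correlations appear \cite{Spohn}. This makes it a basic model of non-equilibrium statistical mechanics. We ask how long the system takes to reach its steady state, and how abruptly it does so.

\subsection{Setup}

\paragraph{Networks.} We use the terminology of \cite{Salez}. A \emph{network} $G=(V,c,\kappa)$ is a finite set $V$ equipped with symmetric conductances $c\colon V\times V\to\dR_+$, vanishing on the diagonal, and with external rates $\kappa\colon V\to\dR_+$. We assume that $G$ is connected and that $\kappa\not\equiv0$. Each vertex $i$ with $\kappa(i)>0$ has its own \emph{reservoir density} $\rho_i\in[0,1]$, and we set
\[
\rho_\star:=\min_{i\colon\kappa(i)>0}\min(\rho_i,1-\rho_i).
\]

\paragraph{State space and generator.} The process lives on $\rX=\{0,1\}^V$ and has generator
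\[
(\mathscr Lf)(x):=\frac12\sum_{i,j\in V}c(i,j)\left[f(x^{i\leftrightarrow j})-f(x)\right]+\sum_{i\in V}\kappa(i)\left[\rho_if(x^{i,1})+(1-\rho_i)f(x^{i,0})-f(x)\right].
\]
Here $x^{i\leftrightarrow j}$ is $x$ with its coordinates $i$ and $j$ swapped, and $x^{i,b}$ is $x$ with its coordinate $i$ set to $b$. We write $(\rP_t)_{t\ge0}$ for the semigroup and $\cB_a$ for the Bernoulli law with mean $a$.

\paragraph{Convergence to the steady state.} Every initial value is eventually erased by a reservoir, so $\rP_t(x,\cdot)$ converges to a law $\pi$ that does not depend on $x$. We define
\[
\dtv(t):=\max_{x\in\rX}\|\rP_t(x,\cdot)-\pi\|_{\tv},\qquad \tmix(\varepsilon):=\min\{t\ge0\colon\dtv(t)\le\varepsilon\}.
\]
A sequence of such processes has \emph{cutoff} if $\tmix(1-\varepsilon)/\tmix(\varepsilon)\to1$ for all $\varepsilon\in(0,\frac12)$. We also use the Hilbert norm $\|\frac\mu\pi-1\|_{L^2_\pi}$. It is at least $2\|\mu-\pi\|_{\tv}$, and its square dominates the relative entropy.

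\paragraph{State of the art.} If all densities are equal, then $\pi$ is a reversible product measure. In this case, following the one-dimensional results of \cite{GNS,GJMM}, Salez \cite{Salez} located the mixing time and characterized cutoff on every network. His upper bound is an $L^2$ computation that relies on the product form of $\pi$.

For unequal densities, cutoff on the segment was conjectured by Gantert, Nestoridi and Schmid \cite{GNS} and proved by Tran \cite{Tran}, by a one-dimensional crossing argument. Tran left the case of densities $0$ and $1$ as a conjecture. (An earlier preprint \cite{CJM} announced cutoff on certain graphs with open boundaries, but \cite{Salez,Tran} treat the question as open.) On general networks, the closest result is the recent one of Schulman and Sinclair \cite{SS}. They show that the spectrum does not depend on the densities, and that the mixing time is within a factor $O(\log|V|)$ of the maximal expected lifetime of a particle. They do not obtain cutoff. The recent cutoff theorems \cite{Chen,HKS} concern the conservative process, which is reversible.

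\paragraph{Our contribution.} We remove the assumption of equal densities from the main theorem of \cite{Salez}, with no restriction on the network. This characterizes cutoff whenever $\rho_\star$ is bounded below. We then show that the characterization cannot be extended to the whole range of densities, and we prove Tran's conjecture.

\subsection{Results}

Let $\Delta$ be the \emph{Laplace matrix} of $G$, given by $\Delta(i,j)=c(i,j)$ for $i\ne j$ and $\Delta(i,i)=-\kappa(i)-\sum_jc(i,j)$. It generates a killed random walk, whose survival probabilities form the vector
\[
\zz(t):=e^{t\Delta}\one .
\]
Let $\lambda>0$ be the smallest eigenvalue of $-\Delta$, and $\psi$ the associated positive unit eigenvector. None of these objects involves the densities. Throughout, $\|\cdot\|$ is the Euclidean norm.

\begin{theorem}[Two-sided estimate]\label{th:main}
For any network, any densities and any $t\ge0$,
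\[
\max_{x\in\{\zero,\one\}}\|\rP_t(x,\cdot)-\pi\|_{\tv}\ \ge\ \frac{\|\zz(t)\|^2}{4+\|\zz(t)\|^2}.
\]
If $\rho_\star>0$, then with $K:=10^4\rho_\star^{-25}$ we also have
\[
\max_{x\in\rX}\left\|\frac{\rP_t(x,\cdot)}{\pi}-1\right\|_{L^2_\pi}\ \le\ \sqrt{\exp\left(K\|\zz(t)\|^2\right)-1}.
\]
\end{theorem}

For equal densities, this is \cite[Theorem 1]{Salez}, where it holds with the better constant $K=1/\rho_\star$. We have not optimized the exponent $25$, and we do not know whether it can be lowered to $1$ in general. Only $\log K$ matters for mixing times, and Theorem \ref{th:counter} below shows that its order is the right one.

\paragraph{Mixing time.} Define $t_\star:=\min\{t\ge0\colon\|\zz(t)\|\le1\}$.

\begin{corollary}[Mixing time]\label{co:mix}
If $\rho_\star>0$, then for all $\varepsilon\in(0,1)$,
\[
t_\star-\frac1{2\lambda}\log\frac4{1-\varepsilon}\ \le\ \tmix(\varepsilon)\ \le\ t_\star+\frac1{2\lambda}\log\frac K{\varepsilon^2}.
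\]
Moreover, $\log\left(\langle\psi,\one\rangle^2\right)\le2\lambda t_\star\le\log|V|$.
\end{corollary}

\paragraph{Window and cutoff.} Subtracting the two bounds gives, for $\varepsilon\in(0,\frac12)$,
\begin{equation}\label{window}
\tmix(\varepsilon)-\tmix(1-\varepsilon)\ \le\ \frac{c_\varepsilon\log(1/\rho_\star)}{\lambda},
\end{equation}
where $c_\varepsilon$ depends only on $\varepsilon$.

\begin{corollary}[Characterization of cutoff]\label{co:cutoff}
Along any sequence of networks and densities, the product condition $\lambda\,\tmix(1/4)\to\infty$ is necessary for cutoff, and the condition
\begin{equation}\label{sufficient}
\frac{\lambda\,\tmix(1/4)}{\log(1/\rho_\star)}\longrightarrow\infty
\end{equation}
is sufficient. In particular, if $\rho_\star$ is bounded away from $0$, cutoff is equivalent to the product condition.
\end{corollary}

\paragraph{Extreme densities.} One would like to drop every hypothesis on the densities, and to conclude that the product condition always implies cutoff. This is false.

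\begin{theorem}[The product condition is not always sufficient]\label{th:counter}
There are $\varepsilon\in(0,\frac12)$ and networks $(G_n)_{n\ge2}$ with $\lambda_n\ge n/6$, each split into two parts $V'$ and $V''$, with the following property. Give the reservoirs of $V'$ a common density $\rho'\in[2^{-1024n},\frac12]$, and those of $V''$ a common density $\rho''\in[0,2^{-1024n}]$. Then for all large $n$,
\[
\tfrac1{10}\ \le\ \tmix(1-\varepsilon)\ \le\ 24\log2,\qquad\qquad\tmix(\varepsilon)\ \ge\ 25\log2 .
\]
Thus the product condition holds, but there is no cutoff.
\end{theorem}

The choice $(\rho',\rho'')=(\frac12,0)$ gives a counterexample with fixed densities. The choice $\rho'=\rho''=2^{-1024n}$ shows that $\log(1/\rho_\star)$ cannot be replaced by a function of smaller order in \eqref{window} or \eqref{sufficient}, even for reversible processes.

Extreme densities can still be handled when the steady state is weakly correlated.

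\begin{theorem}[An upper bound without $\rho_\star$]\label{th:extreme}
Consider any densities in $[0,1]$ such that $h_i:=\pi(x_i=1)\in(0,1)$ for all $i$, and let $\beta:=\max_{i\ne j}|\Cov_\pi(x_i,x_j)|$. Then for all $s,t\ge0$,
\[
\dtv(t+s)^2\ \le\ 17\left(\beta+\|\zz(t)\|_\infty^2\right)\sum_{i\in V}\frac{\zz_i(s)}{h_i(1-h_i)}.
\]
\end{theorem}

\subsection{Examples}

The \emph{box} $[n]^d$ has unit conductances between nearest neighbors, and $\kappa(i)$ is the number of neighbors of $i$ in $\mathbb Z^d\setminus[n]^d$.

\begin{corollary}[Boxes]\label{co:box}
We have
\[
\tmix(\varepsilon)=\frac{n^2\log n}{2\pi^2}+O(n^2)
\]
in each of the following cases.
\begin{enumerate}[(i)]
\item On $[n]^d$, with arbitrary densities such that $\rho_\star>0$. The implicit constant depends only on $\varepsilon$ and $\rho_\star$, and not on $d$.
\item On $[n]$, with $\rho_1=0$ and $\rho_n=1$. The implicit constant depends only on $\varepsilon$.
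\end{enumerate}
\end{corollary}

Part (i) requires no regularity of the boundary densities; for $d=1$ it is the main result of \cite{Tran}. Part (ii) proves \cite[Conjecture 4]{Tran}, with a diffusive window.

\section{Perturbations of stable measures}\label{sec:pert}

In this section and the next, $V=[n]$. We first prove a version of Theorem \ref{th:main} that involves no dynamics. It compares two mixtures of product measures, assuming that a joint generating polynomial is stable.

\subsection{Framework}

Let $\dH$ be the open upper half-plane. A real polynomial in $m$ variables is \emph{stable} if it has no zero in $\dH^m$. By conjugation, it then has none in $(-\dH)^m$.

A \emph{label field} is a random map $\xi\colon\dR^n\to\dR^n$, with finitely many possible values, of the form
\[
\xi_i(\theta)=\begin{cases}\theta_{\sigma(i)}&\text{if }i\in R,\\ a_i&\text{if }i\notin R.\end{cases}
\]
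The set $R\subseteq[n]$, the injection $\sigma\colon R\to[n]$ and the constants $a_i\in[0,1]$ are random, and may depend on one another. The field has \emph{margin} $\delta$ if the $a_i$ always lie in $[\delta,1-\delta]$. It is \emph{stable} if the multi-affine polynomial
\begin{equation}\label{def:F}
F(w,\theta):=\EE\prod_{i=1}^n\left(w_i+\xi_i(\theta)\right)
\end{equation}
is stable in its $2n$ variables. For $\theta\in[0,1]^n$ we set
\[
\mu_\theta:=\EE\Big[\bigotimes_{i=1}^n\cB_{\xi_i(\theta)}\Big],\qquad\qquad\zz_i:=\PP(i\in R).
\]

\begin{proposition}[Upper bound]\label{pr:UB}
Consider a stable label field with margin $\rho_\star\in(0,\frac12]$. For all $x\in[0,1]^n$ and $\theta\in[\rho_\star,1-\rho_\star]^n$,
\[
\sum_{y\in\{0,1\}^n}\frac{\mu_x(y)^2}{\mu_\theta(y)}\ \le\ \exp\left(10^4\rho_\star^{-25}\|\zz\|^2\right).
\]
\end{proposition}

The margin lets us view $\mu_\theta$ as the law of the signs of a hidden configuration observed through Gaussian noise. We reveal this observation gradually, and track how sensitive the conditional means are to $\theta$. Initially the sensitivity is the vector $\zz$, and stability limits its growth at a rate that does not depend on $n$. This bounds a Fisher information. A concentration argument then turns it into an $L^2$ bound.

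\subsection{Consequences of stability}

Differentiating, identifying variables, giving a real value to a variable, and taking limits all turn stable polynomials into polynomials that are stable or zero \cite[Section 2]{Wagner}. If $p$ is stable, factorizing it in its $k$-th variable shows that
\begin{equation}\label{herglotz}
\im\frac{\partial_kp}{p}\le0\quad\text{on }\dH^m,\text{ and hence on }\overline\dH^m\cap\{p\ne0\}.
\end{equation}
We call \emph{Pick function} a real rational function $f$ with $\im f\ge0$ on $\dH$. Such a function has the classical form $f(a)=b_0+b_1a+\sum_kc_k/(t_k-a)$, with $b_1\ge0$, $c_k>0$ and $t_k\in\dR$. The following facts are checked term by term.
\begin{enumerate}[(P1)]
\item If $f$ has no pole in $(0,\infty)$, it is concave there.
\item If $f$ has no pole in $(-\delta,\delta)$, then $|f''(0)|\le2f'(0)/\delta$.
\item If $f$ has no pole in $(-\delta,1+\delta)$, then $f(1)-f(0)\le(1+1/\delta)f'(0)$.
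\end{enumerate}

In the next lemma, (i) and (ii) are the Rayleigh inequality and its discriminant; see \cite[Theorem 3.1]{Wagner} and its proof. Part (iii) is a variant of the Szász inequalities of Borcea and Brändén \cite{BB} and Knese \cite{Knese}. We prove the forms that we need.

\begin{lemma}\label{lm:stable}
Let $p$ be multi-affine and stable with $p(0)=1$. Write $H_i,H_{ij},H_{ijk}$ for the partial derivatives of $\log p$ at $0$. Then:
\begin{enumerate}[(i)]
\item $H_{ij}\le0$ for all $i,j$;
\item $H_{ijk}^2\le4|H_{ij}H_{ik}H_{jk}|$ for distinct $i,j,k$;
\item $|p(w)|\le\exp\big(\sum_iH_iw_i-4\sum_{i,j}H_{ij}\big)$ for all $w\in[-1,1]^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{herglotz}, the restriction of $-\partial_ip/p$ to the $j$-th axis is a Pick function, so its derivative at $0$ is non-negative.

(ii) Setting the other variables to $0$, we may assume that $m=3$. The maps $s_i\mapsto s_i/(1-H_is_i)$ preserve $\dH$. Substitute them into $p$ and multiply by $\prod_i(1-H_is_i)$. The result $\tilde p$ is multi-affine and stable. At $0$, its logarithm has zero gradient, and the same mixed derivatives in distinct variables as $\log p$. Hence
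\[
\tilde p(s)=1+H_{12}s_1s_2+H_{13}s_1s_3+H_{23}s_2s_3+H_{123}s_1s_2s_3.
\]
Applying (i) to $\tilde p$ around the point $(0,0,a)$ gives $H_{12}+H_{123}a-H_{13}H_{23}a^2\le0$ for all $a\in\dR$. The discriminant of this expression is therefore non-positive.

(iii) Let $\zeta:=w+\mathrm i\sqrt3\,\one$. The polynomial $a\mapsto p(w+a\one)$ has only real roots, so $|p(w)|\le|p(\zeta)|$. Each $\zeta_j$ has argument in $[\pi/3,2\pi/3]$, so $p(\pm t\zeta)\ne0$ when $|\arg t|<\pi/3$. Thus $p(t\zeta)=\prod_k(1+\alpha_kt)$, where each $\alpha_k$ makes an angle at most $\pi/6$ with the imaginary axis. It follows that
\[
\log|1+\alpha_k|\le\re\alpha_k+\tfrac12|\alpha_k|^2\le\re(\alpha_k-\alpha_k^2).
\]
Now $\sum_k\alpha_k=\sum_iH_i\zeta_i$ and $-\sum_k\alpha_k^2=\sum_{i,j}H_{ij}\zeta_i\zeta_j$. We conclude using (i) and $\re(\zeta_i\zeta_j)=w_iw_j-3\ge-4$.
\end{proof}

Given a stable label field, we introduce an external field $\ell\in\dR^n$ and define
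\[
\cZ(\ell,\theta):=\EE\prod_{i=1}^n\left(1+(e^{\ell_i}-1)\xi_i(\theta)\right),\qquad\theta\in\dR^n.
\]
In the variables $u_i:=e^{\ell_i}$, this equals $\prod_i(u_i-1)$ times $F(w,\theta)$ evaluated at $w_i=1/(u_i-1)$. Therefore
\begin{equation}\label{Zstable}
\cZ\text{ is a multi-affine stable polynomial in the variables }(u,-\theta).
\end{equation}
For $\theta\in[0,1]^n$ we have $\cZ=\sum_y\mu_\theta(y)e^{\langle\ell,y\rangle}>0$, and we let $\Lambda:=\log\cZ$. From now on, $\partial_i:=\partial/\partial\ell_i$, $D_w:=\sum_kw_k\,\partial/\partial\theta_k$ and $D:=D_\one$. We set
\[
m_i:=\partial_i\Lambda,\qquad C_{ij}:=\partial_i\partial_j\Lambda,\qquad\varphi:=D\Lambda,\qquad g_i:=\partial_i\varphi=Dm_i.
\]
Thus $m$ and $C$ are the mean and covariance of $\mu_\theta$ tilted by $e^{\langle\ell,\cdot\rangle}$. In particular $C_{ii}=m_i(1-m_i)$. At $\ell=0$ we have $m_i=\EE\,\xi_i(\theta)$, so that
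\begin{equation}\label{g0}
g(0,\theta)=\zz .
\end{equation}
Part (ii) of the next lemma is a known property of strongly Rayleigh measures; see \cite{GLP}.

\begin{lemma}[Tilted measures]\label{lm:tilt}
For $\ell\in\dR^n$, $\theta\in[0,1]^n$, $w\in[-1,1]^n$ and $i\ne j$:
\begin{enumerate}[(i)]
\item $C_{ij}\le0$ and $|D_wm_i|\le g_i$;
\item $\sum_{k\ne i}|C_{ik}|\le C_{ii}$;
\item $|D_wC_{ij}|\le2\sqrt{|C_{ij}|\,g_ig_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_{ik}:=\partial m_i/\partial\theta_k$, so that $g_i=\sum_kg_{ik}$. We apply Lemma \ref{lm:stable} to the polynomial \eqref{Zstable}, recentered and normalized at the current point. Since $\partial_i=u_i\,\partial/\partial u_i$ with $u_i>0$, we obtain
\[
C_{ij}\le0,\qquad g_{ik}\ge0,\qquad\left|\frac{\partial C_{ij}}{\partial\theta_k}\right|\le2\sqrt{|C_{ij}|\,g_{ik}g_{jk}}.
\]
This gives (i). Summing over $k$ and using the Cauchy--Schwarz inequality gives (iii).

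For (ii) we may assume that $0<m_i<1$. Write $\cZ=B+u_iA$, where $A,B$ are non-zero polynomials in $(u_k)_{k\ne i}$ with non-negative coefficients. By \eqref{herglotz} at $u_i=0$, the function $f(a):=(B/A)(au)$ is Pick. It is finite and positive on $(0,\infty)$, so (P1) yields $f'(1)\le f(1)$. Adding $\log a$ to every $\ell_k$ with $k\ne i$ turns $m_i$ into $u_i/(u_i+f(a))$. Differentiating at $a=1$,
\[
-\sum_{k\ne i}C_{ik}=\frac{u_if'(1)}{(u_i+f(1))^2}\le m_i(1-m_i).\qedhere
\]
\end{proof}

\subsection{Upper bound}

For the next three lemmas, fix a stable label field with margin $\delta\in(0,\frac14]$ and a point $\theta\in[\delta,1-\delta]^n$. All functions are evaluated at this $\theta$ and regarded as functions of $\ell$. Since $\mu_\theta$ has full support, every partial derivative of $\Lambda$ of positive order is bounded in $\ell$.

Choose $T>0$ such that the Gaussian law $\gamma:=\mathcal N(-T/2,T)$ satisfies $\gamma(0,\infty)=\delta$. The usual tail bound reads $\delta\le\frac12e^{-T/8}$, that is,
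\begin{equation}\label{T}
e^T\le(2\delta)^{-8}.
\end{equation}
Let $W$ be a standard Brownian motion in $\dR^n$, and let $L$ solve
\begin{equation}\label{sde}
\dd L_s=\dd W_s+\left(m(L_s)-\tfrac12\one\right)\dd s,\qquad L_0=0.
\end{equation}
This is Eldan's stochastic localization of $\mu_\theta$ \cite{Eldan,CE}. The operator $\cA_0:=\frac12\sum_j(\partial_j^2-\partial_j)$ annihilates $\cZ$, and the generator of $L$ is its Doob transform
\[
\cA f=\frac{\cA_0(\cZ f)}{\cZ}=\frac12\sum_j\partial_j^2f+\sum_j\left(m_j-\tfrac12\right)\partial_jf.
\]
Consequently,
\begin{equation}\label{law}
L_T\text{ has law }\cZ(\ell,\theta)\,\gamma^{\otimes n}(\dd\ell).
\end{equation}
The following estimate is the core of the proof.

\begin{lemma}[Growth of the sensitivity]\label{lm:growth}
For all $s\ge0$, we have $\EE\|g(L_s)\|^2\le e^s\|\zz\|^2$. Moreover, for all $w\in\dR^n$,
\[
\EE\left[D_w\Lambda(L_T)\right]=0,\qquad\qquad\EE\left[-D^2\Lambda(L_T)\right]\le e^T\|\zz\|^2.
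\]
\end{lemma}

\begin{proof}
The $\theta$-derivatives of $\cZ$ are annihilated by $\cA_0$. They also vanish at $\ell=0$, because $\cZ(0,\cdot)\equiv1$. Hence $D_w\cZ/\cZ$ and $D^2\cZ/\cZ$ are annihilated by $\cA$, and are centered martingales along $L$. In particular $\EE[D_w\Lambda(L_T)]=0$ and $\cA\varphi=0$.

Differentiating the last identity gives $\cA g_i=-\sum_jC_{ij}g_j$. Since $\partial_jg_i=DC_{ij}$, we get
\[
\cA\|g\|^2=\sum_{i,j}\left[(DC_{ij})^2-2C_{ij}g_ig_j\right].
\]
We have $DC_{ii}=(1-2m_i)g_i$ and $(1-2m_i)^2=1-4C_{ii}$, so the diagonal terms add up to $\sum_i(1-6C_{ii})g_i^2$. By Lemma \ref{lm:tilt}, the other terms add up to at most
\[
6\sum_{i\ne j}|C_{ij}|g_ig_j\ \le\ 6\sum_ig_i^2\sum_{j\ne i}|C_{ij}|\ \le\ 6\sum_iC_{ii}g_i^2 .
\]
Thus $\cA\|g\|^2\le\|g\|^2$, and the first claim follows from \eqref{g0} and Grönwall's lemma. Finally, $-D^2\Lambda=\varphi^2-D^2\cZ/\cZ$ and $\cA(\varphi^2)=\|g\|^2$, so that
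\[
\EE\left[-D^2\Lambda(L_T)\right]=\int_0^T\EE\|g(L_s)\|^2\,\dd s\le e^T\|\zz\|^2.\qedhere
\]
\end{proof}

This controls the gradient of $\varphi$ only at typical points. The next lemma shows that the gradient at one point controls all increments from that point. We use the coordinates $r_i:=\tanh(\ell_i/2)\in(-1,1)$, and set
\[
q_i:=\frac{\partial\varphi}{\partial r_i}=\frac{2g_i}{1-r_i^2}.
\]

\begin{lemma}[Increments from one point]\label{lm:harnack}
For all $\ell,\ell'\in\dR^n$, with $\vee$ and $\wedge$ taken coordinatewise,
\[
\varphi(\ell\vee\ell')-\varphi(\ell\wedge\ell')\le\delta^{-1}\|q(\ell)\|\,\|\ell-\ell'\|.
\]
Moreover, $\EE\|q(L_T)\|^2\le e^T\|\zz\|^2/(8\delta^5)$.
\end{lemma}

\begin{proof}
Since $u_i=(1+r_i)/(1-r_i)$, we have $\cZ=Q/\prod_i(1-r_i)$ and $\varphi=DQ/Q$, where
\[
Q(r,\theta):=\EE\prod_{i=1}^n\left(1+r_i(2\xi_i(\theta)-1)\right).
\]
The map $r_i\mapsto u_i$ preserves $\dH$, so $Q$ is stable in $(r,-\theta)$. Also $|2\xi_i(\theta)-1|\le1-2\delta$, so $Q>0$ for $r$ in the larger cube $[-1-2\delta,1+2\delta]^n$.

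View $\varphi$ as a rational function of $r$, and take $r,\tilde r\in(-1,1)^n$. The function $f(a):=\varphi(r+a(\tilde r-r))$ has no pole in $(-\delta,1+\delta)$. By \eqref{herglotz}, $f$ is Pick if $\tilde r\ge r$, and $-f$ is Pick if $\tilde r\le r$. We apply (P3) with $\tilde r=r\vee r'$ and with $\tilde r=r\wedge r'$, and add the results:
\[
\varphi(\ell\vee\ell')-\varphi(\ell\wedge\ell')\le(1+1/\delta)\sum_iq_i(\ell)\,|r_i-r_i'|.
\]
The first claim follows, because $|r_i-r_i'|\le\frac12|\ell_i-\ell_i'|$.

For the second, condition on all coordinates of $L_T$ except the $i$-th. As a function of $r_i$, the polynomial $Q$ is proportional to $1+br_i$, where $b$ is a weighted average of $2\xi_i(\theta)-1$. Hence $|b|\le1-2\delta$. Since $DQ$ is also affine in $r_i$, we have $q_i=A(1+br_i)^{-2}$ for some $A$ not depending on $r_i$. By \eqref{law}, the conditional law of the $i$-th coordinate is $(1+br_i)\bar\gamma(\dd\ell_i)$, where
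\[
\bar\gamma:=\frac{\gamma}{1-r_i}=\tfrac12\mathcal N(-T/2,T)+\tfrac12\mathcal N(T/2,T).
\]
This law is symmetric, and $\int(1-|r_i|)\,\dd\bar\gamma=2\gamma(0,\infty)=2\delta$. The conditional mean of $q_i^2$ is
\[
A^2\int(1+br_i)^{-3}\,\dd\bar\gamma\ \le\ \frac{A^2}{8\delta^3}.
\]
By symmetry and convexity, the conditional mean of $g_i^2$ is
\[
\frac{A^2}4\int\frac{(1-r_i^2)^2}{(1+br_i)^3}\,\dd\bar\gamma\ \ge\ \frac{A^2}4\int(1-r_i^2)^2\,\dd\bar\gamma\ \ge\ \frac{A^2}4\left(\int(1-|r_i|)\,\dd\bar\gamma\right)^2=A^2\delta^2.
\]
Thus $\EE[q_i^2(L_T)]\le\EE[g_i^2(L_T)]/(8\delta^5)$. We sum over $i$ and use Lemma \ref{lm:growth}.
\end{proof}

We can now bound exponential moments. The argument is in the spirit of Talagrand's convex-distance inequality \cite{Talagrand} and of the transport inequalities for diffusions in \cite{DGW}.

\begin{lemma}[Concentration]\label{lm:conc}
Let $f\colon\dR^n\to\dR$ be bounded and smooth, with $|\partial_if|\le Mg_i$ everywhere, for all $i$. Then
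\[
\log\EE\,e^{f(L_T)}\ \le\ \EE f(L_T)+\frac{M^2e^{2T}}{16\,\delta^7}\|\zz\|^2.
\]
\end{lemma}

\begin{proof}
The functions $M\varphi\pm f$ are non-decreasing in each coordinate. Go from $\ell$ to $\ell'$ once through $\ell\vee\ell'$ and once through $\ell\wedge\ell'$, and average the two resulting bounds. With Lemma \ref{lm:harnack}, this gives
\begin{equation}\label{lip}
|f(\ell')-f(\ell)|\le M\left[\varphi(\ell\vee\ell')-\varphi(\ell\wedge\ell')\right]\le\frac M\delta\|q(\ell)\|\,\|\ell-\ell'\|.
\end{equation}
By Lemma \ref{lm:tilt}(ii), the symmetric matrix $C$ has operator norm at most $\frac12$, so $m$ is $\frac12$-Lipschitz. In particular, \eqref{sde} can be solved path by path. Let $L^b$ be the solution when $W$ is replaced by $W+\int_0^\cdot b_s\,\dd s$, and write $|b|^2:=\int_0^T\|b_s\|^2\dd s$. The Boué--Dupuis formula \cite{BD}, which holds for every bounded measurable functional of $W$, gives
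\[
\log\EE\,e^{f(L_T)}=\sup_b\EE\left[f(L_T^b)-\tfrac12|b|^2\right].
\]
The supremum is over progressively measurable $b$ with $\EE|b|^2<\infty$. By Grönwall's lemma,
\[
\|L_T^b-L_T\|\le\int_0^Te^{(T-s)/2}\|b_s\|\,\dd s\le e^{T/2}|b|.
\]
Using \eqref{lip} at $\ell=L_T$ and maximizing over $|b|$, we obtain
\[
f(L_T^b)-\tfrac12|b|^2\le f(L_T)+\frac{M^2e^T}{2\delta^2}\|q(L_T)\|^2.
\]
It remains to take expectations and to use the second part of Lemma \ref{lm:harnack}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:UB}]
Set $\delta:=\rho_\star/2$ and $\hat a:=(a-\delta)/(1-2\delta)$, coordinatewise for vectors. Replacing each constant $a_i$ by $\hat a_i$ produces a label field with margin $\delta$ and the same vector $\zz$. It is stable, since its polynomial is a multiple of $F$ composed with increasing affine maps of the variables. In this proof, $\cZ,\Lambda,m,g,L$ refer to the new field at the point $\hat\theta\in[\delta,1-\delta]^n$, while $\mu_x,\mu_\theta$ refer to the original one.

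By the choice of $T$, for every $a$ the signed measure $(1-\hat a+\hat ae^\ell)\gamma(\dd\ell)$ has total mass $1$. It gives mass $(1-\hat a)\delta+\hat a(1-\delta)=a$ to $(0,\infty)$. Let $O_y$ be the orthant in which $\ell_i>0$ exactly when $y_i=1$. Then
\[
\mu_x(y)=\int_{O_y}\cZ(\ell,\hat x)\,\gamma^{\otimes n}(\dd\ell),
\]
and likewise for $\theta$. The function $\cZ(\cdot,\hat x)$ may change sign, but $\cZ(\cdot,\hat\theta)$ is positive. The Cauchy--Schwarz inequality on each orthant, together with \eqref{law}, yields
\[
\sum_y\frac{\mu_x(y)^2}{\mu_\theta(y)}\le\EE\left[\left(\frac{\cZ(L_T,\hat x)}{\cZ(L_T,\hat\theta)}\right)^2\right].
\]
The vector $w:=\hat x-\hat\theta$ lies in $[-1,1]^n$, because $|x_k-\theta_k|\le1-\rho_\star=1-2\delta$. For real $\ell$, the polynomial $\cZ(\ell,\hat\theta+\cdot)$ is stable by \eqref{Zstable}. By Lemma \ref{lm:stable}(iii), the right-hand side above is therefore at most $\EE\,e^{f(L_T)}$, where
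\[
f:=2D_w\Lambda-8D^2\Lambda .
\]
Lemma \ref{lm:growth} gives $\EE f(L_T)\le8e^T\|\zz\|^2$.

Next, $\partial_if=2D_wm_i-8D^2m_i$. By \eqref{herglotz} and \eqref{Zstable}, the function $a\mapsto m_i(\ell,\hat\theta+a\one)$ is Pick. It has no pole in $(-\delta,\delta)$, since $\hat\theta+a\one\in[0,1]^n$ there. So $|D^2m_i|\le2g_i/\delta$ by (P2). In view of Lemma \ref{lm:tilt}(i), Lemma \ref{lm:conc} applies with $M=17/\delta$. Using \eqref{T}, we conclude that
\[
\log\EE\,e^{f(L_T)}\le\left(8e^T+\frac{289\,e^{2T}}{16\,\delta^9}\right)\|\zz\|^2\le\left(8\rho_\star^{-8}+9248\,\rho_\star^{-25}\right)\|\zz\|^2.\qedhere
\]
\end{proof}

\subsection{Lower bound}

The lower bound uses the same statistic as in \cite{Salez}. If the means of a function $f$ under two laws $\mu,\pi$ differ by $a\ne0$, then
\begin{equation}\label{disting}
\|\mu-\pi\|_{\tv}\ge\frac{a^2}{a^2+2\Var_\mu f+2\Var_\pi f}.
\end{equation}
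Indeed, center $f$ at the midpoint of its two means and write $a^2\le\sum|\mu-\pi|\cdot\sum f^2(\mu+\pi)$.

\begin{lemma}[Lower bound]\label{lm:LB}
Consider a stable label field, and a law $\pi$ on $\{0,1\}^n$ under which distinct coordinates have non-positive covariances. Then
\[
\max_{x\in\{\zero,\one\}}\|\mu_x-\pi\|_{\tv}\ge\frac{\|\zz\|^2}{4+\|\zz\|^2}.
\]
\end{lemma}

\begin{proof}
Take $f(y)=\langle\zz,y\rangle$. Its means under $\mu_\one$ and $\mu_\zero$ differ by $\|\zz\|^2$, so one of them is at distance at least $\|\zz\|^2/2$ from its mean under $\pi$. By Lemma \ref{lm:tilt}(i) at $\ell=0$ and the assumption on $\pi$, all three variances are at most $\|\zz\|^2/4$. Now apply \eqref{disting}.
\end{proof}

\section{Application to exclusion with reservoirs}

\subsection{Graphical construction}\label{sec:graphical}

Attach independent Poisson clocks of rate $c(i,j)$ to the pairs $\{i,j\}$, and of rate $\kappa(i)$ to the vertices $i$. At time $0$, put the label $\theta_i$ on vertex $i$. When a pair rings, its two labels are swapped. When a vertex $i$ rings, its label is replaced by $\rho_i$.

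The labels at time $t$ form a label field $\xi$ with margin $\rho_\star$. The set $R$ consists of the vertices that still carry an initial label, and $\sigma$ records where these labels started. Traced backwards in time, a label performs the killed random walk generated by $\Delta$. Hence $\PP(i\in R)=\zz_i(t)$.

Now run the exclusion process from $\bigotimes_i\cB_{\theta_i}$ with the same clocks. Given the clocks, its coordinates at time $t$ are independent, with means $\xi_i(\theta)$. Therefore
\begin{equation}\label{mixture}
\Big(\bigotimes_i\cB_{\theta_i}\Big)\rP_t=\mu_\theta,\qquad\text{and in particular}\qquad\rP_t(x,\cdot)=\mu_x\quad(x\in\rX).
\end{equation}

\subsection{Stability of the labels}

Borcea, Brändén and Liggett \cite{BBL} discovered that symmetric exclusion preserves stability. We use their argument, keeping the initial condition as a second set of variables.

\begin{lemma}\label{lm:labels}
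For any densities in $[0,1]$ and any $t\ge0$, the above label field is stable.
\end{lemma}

\begin{proof}
Let $F_t$ be the polynomial \eqref{def:F} at time $t$. Then $F_0=\prod_i(w_i+\theta_i)$ is stable, and
\[
\frac{\dd F_t}{\dd t}=\sum_{i<j}c(i,j)(\mathsf S_{ij}-I)F_t+\sum_i\kappa(i)(\mathsf R_i-I)F_t,
\]
where $\mathsf S_{ij}$ swaps $w_i$ and $w_j$, and $\mathsf R_iF:=(w_i+\rho_i)\,\partial F/\partial w_i$. These operators keep the coefficient of $w_1\cdots w_n$ equal to $1$, so the zero polynomial never arises. On multi-affine polynomials, $\mathsf S_{ij}^2=I$ and $\mathsf R_i^2=\mathsf R_i$. By Trotter's formula, it thus suffices to show that $(1-\alpha)I+\alpha\mathsf S_{ij}$ and $(1-\alpha)I+\alpha\mathsf R_i$ preserve stability of multi-affine polynomials, for $\alpha\in[0,1]$.

For the first operator, this is the partial symmetrization theorem of \cite{BBL}; see also \cite[Section 4]{Wagner}. For the second, note that $\partial F/\partial w_i$ is stable. On $\dH^{2n}$ we can thus write $F=(w_i+\Gamma)\,\partial F/\partial w_i$, where $\Gamma$ does not depend on $w_i$. Stability of $F$ forces $\im\Gamma\ge0$. The operator replaces $\Gamma$ by $(1-\alpha)\Gamma+\alpha\rho_i$, which has the same property, so no zero is created in $\dH^{2n}$.
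\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemmas \ref{lm:tilt}(i) and \ref{lm:labels}, distinct coordinates have non-positive covariances under $\rP_t(x,\cdot)$, and hence under the limit $\pi$. Lemma \ref{lm:LB} then gives the lower bound.

For the upper bound, let $\nu_s:=\cB_{1/2}^{\otimes n}\rP_s$. By \eqref{mixture} at time $s$, this is a mixture of product measures with parameters $\theta\in[\rho_\star,1-\rho_\star]^n$. By \eqref{mixture} at time $t$, the law $\nu_{s+t}$ is a mixture of the corresponding $\mu_\theta$. Proposition \ref{pr:UB} and the convexity of $u\mapsto1/u$ give
\[
\sum_y\frac{\rP_t(x,y)^2}{\nu_{s+t}(y)}\le\exp\left(K\|\zz(t)\|^2\right).
\]
Let $s\to\infty$ and subtract $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:mix}]
Since $\Delta$ is symmetric, $\|\zz(t+s)\|\le e^{-\lambda s}\|\zz(t)\|$. At $t=\tmix(\varepsilon)$, Theorem \ref{th:main} forces $\|\zz(t)\|^2\le4/(1-\varepsilon)$, which gives the lower bound. At $t=t_\star+\frac1{2\lambda}\log(K/\varepsilon^2)$ we have $K\|\zz(t)\|^2\le\varepsilon^2$, so $\dtv(t)\le\frac12(e^{\varepsilon^2}-1)^{1/2}\le\varepsilon$. The last claim follows from $\langle\psi,\one\rangle^2\le e^{2\lambda t}\|\zz(t)\|^2\le|V|$.
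\end{proof}

\begin{proof}[Proof of Corollary \ref{co:cutoff}]
Sufficiency follows from \eqref{window}. For necessity, the function $x\mapsto\langle\psi,x\rangle/\langle\psi,\one\rangle$ takes values in $[0,1]$, and its means under $\rP_t(\one,\cdot)$ and $\rP_t(\zero,\cdot)$ differ by $e^{-\lambda t}$. Hence $\dtv(t)\ge\frac12e^{-\lambda t}$, and $\lambda\tmix(\varepsilon)\ge\log\frac1{2\varepsilon}$. Under cutoff, this gives $\liminf\lambda\tmix(1/4)\ge\log\frac1{2\varepsilon}$ for every $\varepsilon<\frac14$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:box}(i)]
Here $\lambda=2d(1-\cos\frac\pi{n+1})$ and $\psi(i)=\prod_{k=1}^d\sqrt{\frac2{n+1}}\sin\frac{\pi i_k}{n+1}$. Thus $\langle\psi,\one\rangle^2\ge\|\psi\|_\infty^{-2}\ge(n/2)^d$. Corollary \ref{co:mix} gives $\tmix(\varepsilon)=\frac d{2\lambda}(\log n+O(1))$, as required.
\end{proof}

\section{Extreme densities}

\subsection{A counterexample}

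As in Aldous's example of a chain without cutoff (see \cite[Chapter 18]{LP}), we use a drift to create a delay. We join two trees at their roots, and choose a time by which each tree alone has mixed. A few initial particles climb the first tree, cross over, and descend the second. They are still present after that time, and they can be detected because the second tree is almost empty.

For integers $N\ge2$ and $A\ge8$, let $\dT(N,A)$ be the complete binary tree with levels numbered $N,\dots,AN$, the root $o$ being at level $N$. The edges between levels $k$ and $k+1$ have conductance $k$. The leaves have external rate $2AN$, and the other vertices have external rate $0$.

\begin{lemma}\label{lm:tree}
On $\dT(N,A)$, we have
\[
\lambda\ge\frac N6,\qquad\|\zz(\log(4A))\|^2\le9\left(\frac34\right)^N,\qquad\zz_o(\log(A/8))\ge\frac14.
\]
\end{lemma}

\begin{proof}
For $s\in(0,1)$, let $f_s$ be the function equal to $s^k$ on level $k$. On every level $k$, including the root and the leaves,
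\begin{equation}\label{super}
\Delta f_s\le k\left[2(s-1)+(1/s-1)\right]f_s=\frac ks(1-s)(1-2s)f_s.
\end{equation}
In particular $\Delta f_{2/3}\le-\frac N6f_{2/3}$. Taking the scalar product with $\psi$ gives the first claim.

Let $y(t):=e^t/(4A)$ and $s(t):=(1+y(t))/(1+2y(t))$, so that $s'=(1-s)(1-2s)$. By \eqref{super}, $\frac{\dd}{\dd t}f_{s(t)}\ge\Delta f_{s(t)}$. Also $f_{s(0)}\ge s(0)^{AN}\ge e^{-N/4}$. The maximum principle yields $\zz(t)\le e^{N/4}f_{s(t)}$. At $t=\log(4A)$ we have $s(t)=2/3$, and so
\[
\|\zz(t)\|^2\le e^{N/2}\sum_{k\ge N}2^{k-N}(4/9)^k=9\left(4\sqrt e/9\right)^N\le9(3/4)^N.
\]

For the last claim, regard killing as a jump to level $AN+1$. The walk from $o$ first jumps to level $N+1$, so we may start it there. Until it hits $N$ or $AN+1$, its level $k_t$ increases at rate $2k_t$ and decreases at rate $k_t-1$. It therefore hits $N$ with probability at most $\frac12$. Moreover, $e^{-t}(k_t+1)$ stopped at these two levels is a martingale. So the probability of reaching $AN+1$ by time $t$ without hitting $N$ is at most $e^t(N+2)/(AN+2)\le2e^t/A$. This equals $\frac14$ at $t=\log(A/8)$.
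\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
Let $G':=\dT(4096n,2^{22})$ and $G'':=\dT(n,2^{10})$, with vertex sets $V',V''$ and survival vectors $\zz',\zz''$. We obtain $G_n$ by joining the two roots with a \emph{bridge} of conductance $1$. Adding an edge increases the quadratic form of $-\Delta$, so $\lambda_n\ge n/6$. Set $t_0:=24\log2$ and $t_1:=25\log2$. We estimate $\dtv$ at three times.

\emph{Time $1/10$.} Write $G'=\dT(N,A)$. It has $2^{(A-1)N}$ leaves, and the walk leaves each of them at total rate at most $3AN$. Hence $\|\zz(1/10)\|^2\ge2^{(A-1)N}e^{-0.6AN}\to\infty$. By Theorem \ref{th:main}, $\dtv(1/10)\to1$.

\emph{Time $t_0$.} Lemma \ref{lm:tree} gives
\[
\frac{\|\zz'(t_0)\|^2}{\rho'}\le9\left(2\,(3/4)^4\right)^{1024n}\to0,\qquad\langle\zz''(t_0),\one\rangle=\|\zz''(t_0/2)\|^2\le9(3/4)^n\to0.
\]
Without the bridge, both trees are thus within $o(1)$ of their steady states at time $t_0$, uniformly in the initial state. For $G'$ this is \cite[Theorem 1]{Salez}, that is, Theorem \ref{th:main} with $K=1/\rho'$. For $G''$ it holds because, with probability $1-o(1)$, no initial label survives. The bridge stays silent during $[0,t_0]$ with probability $2^{-24}$. Comparing the processes started from $x$ and from $\pi$ on this event, we get
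\[
\dtv(t_0)\le1-2^{-24}+o(1).
\]

\emph{Time $t_1$.} Let $Y$ be the number of particles in $V''$. We first bound $\EE_\pi Y$ by running the stationary process for time $t_0$. A particle that is then in $V''$ was created by a reservoir of $V''$, or has crossed the bridge, or has stayed in $V''$ throughout. Hence, for large $n$,
\[
\EE_\pi Y\le\rho''|V''|+t_0+\langle\zz''(t_0),\one\rangle\le20,
\]
where we used $|V''|\le2^{1024n}$.

Let $\Delta_0$ be the Laplace matrix without the bridge, and $E$ the adjacency matrix of the bridge. Entrywise, $\Delta\ge\Delta_0+E-I$, so that $e^{t\Delta}\ge e^{-t}\int_0^te^{u\Delta_0}Ee^{(t-u)\Delta_0}\dd u$. By the symmetry of $\Delta_0$,
\[
\sum_{i\in V''}\zz_i(t_1)\ge e^{-t_1}\int_0^{t_1}\zz''_o(u)\,\zz'_o(t_1-u)\,\dd u\ge2^{-25}\cdot\frac{\log2}{16}\ge2^{-30}.
\]
Here we kept only $u\in[6\log2,7\log2]$, where both factors are at least $\frac14$ by Lemma \ref{lm:tree}. The left-hand side is the difference between the means of $Y$ under $\rP_{t_1}(\one,\cdot)$ and $\rP_{t_1}(\zero,\cdot)$. One of these means thus differs from $\EE_\pi Y$ by some $a\ge2^{-31}$. Under each of the three laws, the variance of $Y$ is at most its mean, since covariances are non-positive. By \eqref{disting},
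\[
\dtv(t_1)\ge\frac{a^2}{a^2+2a+80}>2^{-70}.
\]
The theorem follows with $\varepsilon=2^{-70}$.
\end{proof}

\subsection{Weakly correlated steady states}

Theorem \ref{th:extreme} rests on a simpler mechanism. During the last $s$ units of time, the reservoirs erase most coordinates, and the surviving ones are nearly independent.

\begin{proof}[Proof of Theorem \ref{th:extreme}]
Write $\zz=\zz(t)$, and let $m^x$ and $C^x$ be the mean and covariance of $\mu_x=\rP_t(x,\cdot)$. Set
\[
B:=3\left(\beta+\|\zz\|_\infty^2\right),\qquad\qquad\Sigma:=\sum_i\frac{\zz_i(s)}{h_i(1-h_i)}.
\]
We will prove that $\dtv(t+s)^2\le2eB\Sigma$, which suffices since $6e<17$. We may assume that $eB\Sigma\le\frac12$.

\emph{First and second moments.} Since $\pi=\sum_x\pi(x)\mu_x$, the numbers $h_i$ and $(m_i^x)_{x\in\rX}$ lie in an interval of length $\zz_i$. In particular $(m_i^x-h_i)^2\le B$. Fix $i\ne j$. Integrating Lemma \ref{lm:tilt}(iii) at $\ell=0$ along the segment from $x'$ to $x$, and using \eqref{g0}, we get
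\[
|C^x_{ij}|^{1/2}\le|C^{x'}_{ij}|^{1/2}+(\zz_i\zz_j)^{1/2}.
\]
If $X\sim\pi$, the law of total covariance and the inequality $C^X_{ij}\le0$ give
\[
\EE|C^X_{ij}|=-\Cov_\pi(x_i,x_j)+\Cov(m_i^X,m_j^X)\le\beta+\tfrac14\zz_i\zz_j.
\]
Hence $|C^x_{ij}|\le2\,\EE|C^X_{ij}|+2\zz_i\zz_j\le B$ for every $x$.

\emph{Higher moments.} Let $A\subseteq V$ have size $k\ge1$, and consider the monic polynomial
\[
p_A(a):=\sum_y\mu_x(y)\prod_{i\in A}(a+y_i-h_i).
\]
It is obtained from $F_t$ by differentiating in $w_i$ for $i\notin A$, and then setting $\theta=x$ and $w_i=a-h_i$. Its roots $\alpha_1,\dots,\alpha_k$ are therefore real. Its coefficients of degree $k-1$ and $k-2$ show that
\[
\sum_l\alpha_l^2=\sum_{i\in A}(m_i^x-h_i)^2-\sum_{i,j\in A,\,i\ne j}C^x_{ij}\le k^2B.
\]
By the inequality of arithmetic and geometric means, $p_A(0)^2=\prod_l\alpha_l^2\le(kB)^k$.

\emph{Erasure.} Let $\nu:=\bigotimes_i\cB_{h_i}$. Run the graphical construction for time $s$, and let $S:=\sigma(R)$ be the set of vertices whose initial label survives. Given the clocks, the final state depends on the initial one only through its restriction to $S$. Writing $\mu_x^S,\nu^S$ for the marginals on $S$, and expanding in the orthonormal product basis of $L^2(\nu^S)$, we obtain
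\[
4\|\mu_x\rP_s-\nu\rP_s\|_{\tv}^2\le\EE\left\|\frac{\mu_x^S}{\nu^S}-1\right\|^2_{L^2(\nu^S)}=\sum_{A\ne\emptyset}\frac{\PP(A\subseteq S)\,p_A(0)^2}{\prod_{i\in A}h_i(1-h_i)}.
\]
Reversing the clocks in time shows that $S$ has the same law as $R$. The indicator of $R$ is an exclusion process with empty reservoirs, started from $\one$. It is negatively dependent \cite[Section 3.2]{Salez}, meaning that $\PP(A\subseteq R)\le\prod_{i\in A}\zz_i(s)$ for all $A$. The last sum is thus at most
\[
\sum_{k\ge1}(kB)^k\frac{\Sigma^k}{k!}\le\sum_{k\ge1}(eB\Sigma)^k\le2eB\Sigma.
\]
So every law $\rP_{t+s}(x,\cdot)$ is within $\frac12\sqrt{2eB\Sigma}$ of $\nu\rP_s$. The same is true of their mixture $\pi$, and the triangle inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:box}(ii)]
The lower bound is obtained as in part (i), since it only uses the first half of Theorem \ref{th:main}. For the upper bound, recall the classical formulas \cite{Spohn}
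\[
h_i=\frac i{n+1},\qquad\Cov_\pi(x_i,x_j)=-\frac{h_i(1-h_j)}n\quad(i<j),
\]
which give $\beta\le1/n$. The spectral expansion of $\zz$ reads $\zz_i(s)=\sum_{k=1}^nb_ke^{-\lambda_ks}\sin(k\pi h_i)$, with $|b_k|\le2$ and $\lambda_k=4\sin^2\frac{k\pi}{2(n+1)}$. We have $|\sin(k\pi h_i)|\le4k\,h_i(1-h_i)$, and $\lambda_k-\lambda\ge k^2/(n+1)^2$ for $k\ge2$. Hence there is a universal constant $c_1$ such that
\[
\zz_i(s)\le c_1e^{-\lambda s}h_i(1-h_i)\qquad\text{for all }s\ge(n+1)^2.
\]
Take $t:=\frac{\log n}{2\lambda}+(n+1)^2$, so that $\|\zz(t)\|_\infty^2\le c_1^2/n$. For $s\ge(n+1)^2$, Theorem \ref{th:extreme} yields
\[
\dtv(t+s)^2\le17(1+c_1^2)\,c_1e^{-\lambda s}.
\]
This is at most $\varepsilon^2$ for some $s=O(n^2)$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} J. Borcea and P. Brändén. The Lee--Yang and Pólya--Schur programs. I. Linear operators preserving stability. \emph{Invent. Math.} 177, 2009.

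\bibitem{BBL} J. Borcea, P. Brändén and T. M. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem{BD} M. Boué and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26, 1998.

\bibitem{Chen} J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304, 2026.

\bibitem{CJM} J. P. Chen, M. Jara and R. Marinho. Cutoffs for exclusion processes on graphs with open boundaries. arXiv:2011.08718, 2020.

\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.

\bibitem{DGW} H. Djellout, A. Guillin and L. Wu. Transportation cost-information inequalities and applications to random dynamical systems and diffusions. \emph{Ann. Probab.} 32, 2004.

\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

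\bibitem{GNS} N. Gantert, E. Nestoridi and D. Schmid. Mixing times for the simple exclusion process with open boundaries. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{GLP} S. Ghosh, T. M. Liggett and R. Pemantle. Multivariate CLT follows from strong Rayleigh property. \emph{ANALCO}, 2017.

\bibitem{GJMM} P. Gonçalves, M. Jara, R. Marinho and O. Menezes. Sharp convergence to equilibrium for the SSEP with reservoirs. arXiv:2110.06353, 2021.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187, 2026.

\bibitem{Knese} G. Knese. Global bounds on stable polynomials. arXiv:1708.01699, 2017.

\bibitem{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

\bibitem{Salez} J. Salez. Universality of cutoff for exclusion with reservoirs. \emph{Ann. Probab.} 51, 2023. arXiv:2201.03463.

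\bibitem{SS} L. J. Schulman and A. Sinclair. Mixing times and spectra of non-equilibrium symmetric exclusion processes on general graphs. arXiv:2607.22991, 2026.

\bibitem{Spohn} H. Spohn. Long range correlations for stochastic lattice gases in a non-equilibrium steady state. \emph{J. Phys. A} 16, 1983.

\bibitem{Talagrand} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IHÉS} 81, 1995.

\bibitem{Tran} H.-Q. Tran. Cutoff for the non reversible SSEP with reservoirs. arXiv:2211.14687, 2022.

\bibitem{Wagner} D. G. Wagner. Multivariate stable polynomials: theory and applications. \emph{Bull. Amer. Math. Soc.} 48, 2011.

\end{thebibliography}

\end{document}
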